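\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ee}{\mathbf e}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\br}[1]{\langle #1\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}{Problem}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title{Missing cyclotomic factors and Orlik's conjecture\\ on integral monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f$ be a quasihomogeneous polynomial with an isolated singularity. Orlik conjectured in 1972 that the monodromy of $f$ is conjugate over $\Z$ to its rational canonical form. We prove the conjecture for all weights and any number of variables. The proof refines Nielsen's product formula for periodic maps to a formula for Reidemeister torsion, and shows that a cyclotomic factor can be missing from the characteristic polynomial only when the weights satisfy a strong symmetry condition. We also obtain K.~Saito's conjecture on eigenvalues of maximal order.
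\end{abstract}

\section{Introduction}

Let $f\in\C[x_1,\dots,x_n]$ be quasihomogeneous of degree one, the variable $x$ having weight $q_x=v_x/u_x\in(0,1)$ in lowest terms. Suppose that the origin is the only critical point of $f$. The Milnor lattice
\[
H=\widetilde H_{n-1}(f^{-1}(1);\Z)
\]
carries a monodromy automorphism $t$ of finite order. Its characteristic polynomial is a product $\prod_m\Phi_m^{\nu(m)}$ of cyclotomic polynomials, which Milnor and Orlik computed from the weights \cite{MO}. For a general integral matrix of finite order this polynomial is far from determining the conjugacy class, since extensions between the cyclotomic pieces and ideal classes both intervene. Orlik \cite[Conjecture 3.1]{Or} predicted that the following question nevertheless has a positive answer.

\begin{problem}\label{prob}
Put $P_j=\prod_{\nu(m)\ge j}\Phi_m$. Is $H$ isomorphic to
\[
M=\bigoplus_{j\ge1}\Z[z]/(P_j),
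\]
with $t$ acting as multiplication by $z$?
\end{problem}

Hertling and Mase \cite{HM,HM2}, building on Orlik--Randell \cite{OR} and Cooper \cite{Co}, proved this for invertible polynomials, that is, for Thom--Sebastiani sums of chains and cycles. Their theorem contains the previously known cases, including plane curves. Recent computations for Sasaki--Einstein links still rely on these special forms; see for instance \cite{JKPW}. We remove the restriction.

\begin{theorem}\label{main}
For every isolated quasihomogeneous singularity, $H\cong M$.
\end{theorem}

One step of our proof has a parallel in the work of Koberda and Michalak \cite{KM}. They derive Nielsen's formula by counting orbits of cells, which gives a geometric meaning to the exponents in the unique expression $\prod_k(z^k-1)^{a_k}$ of a characteristic polynomial. They then use it to decide which cyclotomic polynomials can occur. On a Milnor fibre the same count shows that $\nu(m)=\nu(mp^j)$ holds exactly when $\Phi_m$ is missing from the characteristic polynomial of a certain fixed set. These equalities are where an ideal class could obstruct Theorem~\ref{main}, and the obstruction is expressed by the Reidemeister torsions of the fixed sets.

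We are therefore led to study missing factors. Write $\nu(\zeta)$ for the multiplicity of the eigenvalue $\zeta$. Call an integer $e\ge3$ \emph{balanced} if the variables with $e\mid u_x$ can be grouped into pairs $\{x,x'\}$ with $v_x\equiv-v_{x'}\pmod e$.

\begin{theorem}\label{balance}
Let $\zeta$ be a root of unity with $\nu(\zeta)=0$. If $e\ge3$ is not balanced, then $\nu(\zeta\psi)$ has the same value for all roots of unity $\psi$ of order $e$.
\end{theorem}

Poincar\'e duality computes the squared absolute value of each torsion. Theorem~\ref{balance} lets us extract square roots compatibly for all fixed sets at once, and this kills the obstruction. Most of the difficulty in Theorem~\ref{balance} arises when $t$ has even order.

Several tools come from earlier work. The $p$-adic step is Smith theory, in the form familiar from Dade's endo-permutation modules \cite{Da}. The duality formula is a version of L\"uck's Poincar\'e torsion \cite{Lu}. The passage from local to global uses the classical theory of genera of lattices and Swan's argument with cyclotomic units \cite{Sw}. Lemma~\ref{nonvan} is modelled on the nonvanishing theorem of Larson--Payne--Stapledon \cite{LPS}, and is proved with Gamma series in the manner of Gelfand--Kapranov--Zelevinsky. Lemma~\ref{ext} is a variant of a theorem of Sun and Wan \cite{SW}.

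Section~2 collects standard facts. Section~3 treats the product formula and the torsion. Section~4 proves Theorem~\ref{balance}, and Section~5 proves Theorem~\ref{main}. Section~6 contains the application to Saito's conjecture.

\section{Basic notions}

A system of weights is \emph{admissible} if it belongs to an isolated singularity. In that case a generic polynomial of degree one has an isolated singularity. We allow $n=0$, with $H=\Z$. Put $\ee(s)=e^{2\pi is}$ and $\xi_x=\ee(q_x)$, and let $d$ be the least common multiple of the $u_x$. The monodromy is induced by $t=\operatorname{diag}(\xi_x)$, which generates a cyclic group $G$ of order $d$.

We identify a $d$th root of unity $\zeta$ with the character of $G$ sending $t$ to $\zeta$, so that $\zeta(g)$ and $\ker\zeta$ make sense. A diagonal matrix is a \emph{reflection} if it moves exactly one variable. For a set $U$ of variables, $t_U$ acts as $t$ on $U$ and fixes the other variables. The symbol $[\mathcal P]$ is $1$ if $\mathcal P$ holds and $0$ otherwise.

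We use four standard facts; see \cite{MO} and \cite[Section 3]{HZ}.

\begin{itemize}
\item[(B1)] If $g$ is a diagonal symmetry of $f$ of finite order, then $f$ restricts to an isolated singularity on the fixed space of $g$. The Milnor number is $\prod(1/q_x-1)$, so the Lefschetz formula gives
\[
\tr(g\mid H)=\prod_x\Bigl(\frac{[g\text{ fixes }x]}{q_x}-1\Bigr).
\]
\item[(B2)] The number $\nu(\zeta)$ is the dimension of the subspace of $\Omega^n/df\wedge\Omega^{n-1}$ spanned by the forms $x^c\frac{dx_1}{x_1}\cdots\frac{dx_n}{x_n}$ with all $c_i\ge1$ and $\ee(\deg c)=\zeta$. Here $\Omega^*$ denotes polynomial forms.
\item[(B3)] For every set $J$ of variables, at least $|J|$ variables $x$ have the property that $x$ times some monomial in $J$ has degree one. Indeed, the partial derivatives have no common zero on $\C^J\setminus0$.
\item[(B4)] Deleting two variables whose weights add up to $1$, or one variable of weight $1/2$, preserves admissibility, by the graded splitting lemma. By (B1), the first operation preserves the eigenvalues and the second changes their sign. By (B3), one of them is available unless all weights are less than $1/2$.
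\end{itemize}

We write $\alpha\sim\beta$ if $\alpha/\beta$ lies in $\Q^*$, or in $\Q_p^*$ when we work $p$-adically. For a root of unity $\psi$, put $\br\psi=1-\psi$ if $\psi\ne1$, and $\br1=1$.

\section{Nielsen's formula and Reidemeister torsion}

\subsection{The product formula}

Let $X=\{x\in S^{2n-1}:\operatorname{Re}f(x)\ge0\}$. By Euler's identity, $0$ is a regular value of $\operatorname{Re}f$ on the sphere, so $X$ is a compact $G$-manifold. The set $\{\operatorname{Re}f>0\}\subset\C^n$ is the product of the interior of $X$ with a ray, and also of $f^{-1}(1)$ with a half-plane. Thus the reduced homology of $X$ is $H$, in degree $n-1$.

By a \emph{fixed set} we mean the fixed set $Y\subset X$ of a subgroup of $G$. It is the corresponding manifold for the fixed variables. We use a subscript $Y$ for its invariants, such as $\nu_Y$ and $d_Y$. Nothing in this section or in Section~5.1 requires $G$ to act faithfully, so the results there apply to each fixed set in place of $X$.

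Choose a smooth equivariant triangulation of $X$. Such triangulations exist and are unique up to equivariant PL homeomorphism \cite{Il}. Let $-a_k$ be the number of orbits of length $k$ of simplices, counted with the sign $(-1)^{\dim}$ and including the empty simplex. An orbit of length $k$ has characteristic polynomial $z^k-1$. Hence, as in \cite[Section 3]{KM},
\begin{equation}\label{nielsen}
\det(z-t\mid H)^{(-1)^n}=\prod_{k\mid d}(z^k-1)^{a_k},
\qquad
E(\zeta):=(-1)^n\nu(\zeta)=\sum_{k\mid d}a_k[\zeta^k=1].
\end{equation}
For the fixed set of $t^e$ one keeps just the terms with $k\mid e$.

The following notation is used whenever a prime $p$ has been fixed. Let $h=\ord_pd$, let $m_0$ be a divisor of $d$ prime to $p$, and put $m_s=m_0p^s$ for $0\le s\le h$. Let $X_l$ be the fixed set belonging to the variables with $\ord_pu_x\le l$, and let $n_l$ be their number. Let $b_j$ be the sum of the $a_k$ with $m_0\mid k$ and $\ord_pk=j$. Then $E_{X_l}(m_s)=b_s+\dots+b_l$, and therefore
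\begin{equation}\label{diff}
\nu(m_s)-\nu(m_r)=(-1)^{n-n_{r-1}}\,\nu_{X_{r-1}}(m_s)\qquad(s\le r,\ r\ge1).
\end{equation}
The sign depends only on $p$ and $r$. The resulting monotonicity of $\nu$ is that of \cite[Theorem 12.1]{HM}.

\subsection{Torsion at a prime}

Choose an oriented simplex in each orbit. For $\zeta$ of order $m$, the augmented complex $\widetilde C(Y)\otimes_{\Z G}\Q(\zeta)$ then has a basis indexed by the orbits of length divisible by $m$. Given a basis of its homology, it has a torsion $\tau_Y(\zeta)$, also written $\tau_Y(m)$, defined up to sign \cite{Mi}. Our convention is that multiplication by $\lambda$ from degree $j+1$ to degree $j$ has torsion $\lambda^{(-1)^j}$. When $\nu_Y(m)=0$ no homology basis is needed.

Fix $p$ and $m_0$. Write the root of order $m_s$ as $\zeta_0\omega_s$, where $\zeta_0$ has order $m_0$ and $\omega_s$ has order $p^s$. Put
\[
O=\Z_p\otimes\Z[\zeta_0],\qquad A_l=O[z]/(z^{p^l}-1),\qquad
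D(s)=\prod_{j<s}(1-\omega_s^{p^j})^{b_j}.
\]
The map $t\mapsto\zeta_0z$ identifies $\Z_p[G]$ with the product of the rings $A_h$ over all $m_0$. Let $H_l=\widetilde H_{n_l-1}(X_l)\otimes_{\Z G}A_h$.

\begin{proposition}\label{local}
\begin{itemize}
\item[(a)] The module $H_l$ is a direct sum of modules $A_l/(g)$, where the $g\in\Z[z]$ are divisors of $z^{p^l}-1$, totally ordered by divisibility.
\item[(b)] Use the nonzero images of suitable generators of these summands as homology bases. Then there are units $U_l\in A_l$ such that, for $s\le l$,
\[
\tau_{X_l}(m_s)\sim D(s)^{\lceil(n_l-n_{s-1})/2\rceil}\,U_s(\omega_s)\cdots U_l(\omega_s).
\]
For $s=0$ the first factor is $1$.
\item[(c)] If $1\le s\le l$, the number $n_l-n_{s-1}$ is odd, and $\nu_{X_l}(m_s)=0$, then $D(s)=1$.
\end{itemize}
\end{proposition}

\begin{proof}
The ring $O$ is a product of discrete valuation rings, and we argue in each factor. All ranks which occur are the same in every factor. Hence so are the signs in the formulas for torsion, and they may be ignored.

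For $l=0$ the complex and its homology are free over $O$, so the torsion is a unit. Let $l\ge1$ and $\delta=n_l-n_{l-1}$. If $\delta=0$, take $U_l=1$. Otherwise $C(X_l,X_{l-1})\otimes A_h$ is a complex of free $A_l$-modules, whose homology is $O$-free and lies in degrees $n_{l-1}$ and $n_l-1$.

Split it as the sum of a contractible complex and a minimal complex $R$. The lowest nonzero term of $R$ carries homology, by Nakayama's lemma. The highest one carries homology modulo $p$, because the differential kills its socle. We obtain an exact sequence
\begin{equation}\label{res}
0\to H_l\to R_{n_l-1}\to\dots\to R_{n_{l-1}}\to H_{l-1}\to0.
\end{equation}
This is the beginning of a minimal free resolution of $H_{l-1}$, together with a free summand common to $H_l$ and $R_{n_l-1}$. The minimal resolution of $A_l/(g)$ has differentials $g,g',g,\dots$, where $gg'=z^{p^l}-1$. So $H_l$ arises from $H_{l-1}$ by keeping every $g$ if $\delta$ is even, replacing every $g$ by $g'$ if $\delta$ is odd, and adding free summands. This proves (a) and specifies the generators.

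Passing from the simplicial basis to the bases just described changes the torsion by the value of a unit $U_l$. By multiplicativity, the rest of $\tau_{X_l}/\tau_{X_{l-1}}$ is the torsion of \eqref{res} at $z=\omega_s$. A summand $A_l/(g)$ of $H_{l-1}$ contributes the $(-1)^{n_{l-1}}$th power of
\[
g(\omega_s)^{\lceil\delta/2\rceil}\quad\text{if }g(\omega_s)\ne0,
\qquad\qquad
g'(\omega_s)^{-\lfloor\delta/2\rfloor}\quad\text{if }g(\omega_s)=0.
\]
Recall that $\Phi_{p^j}(\omega_s)=p$ for $j>s$. If a summand first appears at a level $\ge s$, then its polynomial is always divisible by $z^{p^s}-1$ or prime to it. Such a summand contributes only powers of $p$.

Now follow a summand with polynomial $g_0$ at level $s-1$. At level $l$ its polynomial vanishes at $\omega_s$ exactly when $n_l-n_{s-1}$ is odd. Whichever of $g(\omega_s)$ and $g'(\omega_s)$ is nonzero equals $g_0(\omega_s)$ times a power of $p$. The step to level $l$ thus contributes $g_0(\omega_s)^{(-1)^{n_{s-1}}}$ to the power $\lceil\delta/2\rceil$ or $\lfloor\delta/2\rfloor$, according as $n_{l-1}-n_{s-1}$ is even or odd. These exponents add up to $\lceil(n_l-n_{s-1})/2\rceil$.

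By \eqref{nielsen}, the product of $g_0(\omega_s)^{(-1)^{n_{s-1}}}$ over the summands of $H_{s-1}$ is $\pm D(s)$. This proves (b). Under the hypothesis of (c), every summand of $H_{s-1}$ would contribute to $\nu_{X_l}(m_s)$, so there are none.
\end{proof}

\subsection{Duality}

Let $F$ be an integer valued function on the $d$th roots of unity which depends only on the order. For $u\mid d$ and $a\ge1$, put
\[
\Theta_{u,a}(F;\zeta)=\prod_{\psi^u=1}\br{\psi^a}^{F(\zeta/\psi)}.
\]
This is Galois equivariant in $\zeta$, so it lies in $\Q(\zeta)^*$. For each variable fix a positive integer $v_x^*$, prime to $d$, with $v_xv_x^*\equiv1\pmod{u_x}$.

\begin{proposition}\label{dual}
If $\nu(\zeta)=0$, then $|\tau_X(\zeta)|^2\sim\prod_x|\Theta_{u_x,v_x^*}(E;\zeta)|$.
\end{proposition}

\begin{proof}
Both sides are rational for $\zeta=1$, so let $\zeta\ne1$. For $K\le G$, let $\sigma_K$ be the absolute value of the torsion of the $K$-space $S^{2n-1}$ at $\zeta|_K$. If $\zeta|_K=1$, put $\sigma_K=1$.

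Suppose $\zeta|_K\ne1$, and filter the sphere by the number of nonzero coordinates. The strata are products of open simplices with tori, on which $K$ acts by translations. Tori of dimension at least two contribute $1$ to $\sigma_K$. The circle of $x$ contributes $|1-\ee(j/o)|$ if $\zeta|_K=\xi_x^j|_K$, where $o$ is the order of $\xi_x|_K$. It contributes $1$ if there is no such $j$. The product of $1-\ee(j'/u_x)$ over the residues $j'$ modulo $u_x$ with $j'\equiv j\pmod o$ is $1-\ee(j/o)$. So, for every $K$,
\[
\sigma_K\sim\prod_x|\Theta_{u_x,v_x^*}(F_K;\zeta)|,\qquad\text{where }F_K(\xi)=[\,\xi|_K=1\,].
\]

The closure of $S^{2n-1}\setminus X$ is the image of $X$ under $\operatorname{diag}(\ee(q_x/2))$. Hence $\sigma_G=|\tau_X|\,|\tau_{(X,\partial X)}|$. We compute the last factor from the blocks dual to the simplices of $X$. The block dual to a $j$-simplex with stabilizer $K$ is the disc of a $K$-representation $V$ with $V\oplus\R^{j+1}\cong\C^n$. If $\zeta|_K\ne1$, this disc is acyclic relative to its boundary, and its orbit contributes $\sigma_K^{(-1)^j}$. The remaining orbits form the conjugate dual of the complex of $X$, up to rational rescaling of the basis. As $\dim X$ is odd, they contribute $|\tau_X|$ up to a rational factor.

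Thus $|\tau_X|^2\sim\prod_K\sigma_K^{a_{[G:K]}}$, the factor $\sigma_G$ accounting for the empty simplex. Finally, $E=\sum_Ka_{[G:K]}F_K$ by \eqref{nielsen}.
\end{proof}

\section{Missing cyclotomic factors}

\subsection{A criterion for eigenvalues}

\begin{lemma}\label{nonvan}
Let $x^{\alpha_1},\dots,x^{\alpha_n}$ be monomials of degree one whose exponents form a basis of $\Q^n$, with dual basis $\beta_1,\dots,\beta_n$. Let $b\in\Z^n$. Call a variable \emph{covered} if it occurs in some $x^{\alpha_j}$ with $\beta_j(b)\notin\Z$. Suppose that $\lambda\in\Q^n$ is supported on the covered variables, and that each uncovered variable occurs in some $x^{\alpha_j}$ with $\beta_j(\lambda)\ne0$. Then $\nu(\ee(\deg b))>0$.

The same holds if the admissible system consists of $x_1,\dots,x_n$ and two more variables $y,Z$, with $Z^2y$ of degree one.
\end{lemma}

\begin{proof}
Put $f_0=\sum x^{\alpha_j}$. Identify $\Omega^n$ with the span of the $x^c$ with all $c_i\ge1$, as in (B2). The image of $d-df_0\wedge$ is spanned by the elements
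\begin{equation}\label{rel}
c_ix^c-\sum_j\alpha_{ji}x^{c+\alpha_j},\qquad c_i\ge0,\quad c_l\ge1\ (l\ne i).
\end{equation}
The entire function $\gamma(s)=e^{\pi is}/\Gamma(1-s)$ satisfies $\gamma(s+1)=s\gamma(s)$ and vanishes exactly at the positive integers. Define
\[
\Lambda_\delta(x^c)=\prod_j\gamma\bigl(\beta_j(c+\delta\lambda)\bigr)\qquad\text{for }c\in b+\textstyle\sum\Z\alpha_j,
\]
and let $\Lambda_\delta$ vanish on other monomials. Its value on \eqref{rel} is $-\delta\lambda_i\Lambda_\delta(x^c)$.

Let $r$ be the least order of vanishing of $\Lambda_\delta(x^c)$ at $\delta=0$, over those $c$ whose uncovered coordinates are positive. This is finite: take $\beta_j(c)=0$ when $\beta_j(b)\in\Z$ and $\beta_j(\lambda)=0$, and $\beta_j(c)>0$ otherwise. Adding to $c$ an $\alpha_j$ with $\beta_j(b)\notin\Z$ does not change the order, so $r$ is attained at some $c^0$ with all coordinates positive.

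Let $\Lambda$ be the coefficient of $\delta^r$ in $\Lambda_\delta$. Then $\Lambda(x^{c^0})\ne0$. Moreover $\Lambda$ kills \eqref{rel}: if $x_i$ is uncovered then $\lambda_i=0$, and otherwise $\Lambda_\delta(x^c)$ has order at least $r$. In the presence of $y$ and $Z$, add $Z^2y$ to $f_0$, and tensor $\Lambda$ with the functional which sends $y^kZ^{2k}$ to $(k-1)!$ and other monomials to zero.

Over $\C((\varepsilon))$, the polynomial $f_\varepsilon=f_0+\varepsilon f$ has an isolated singularity. The functional $\omega\mapsto\Lambda(e^{-\varepsilon f}\omega)$ kills the image of $d-df_\varepsilon\wedge$, but does not kill all forms of degree congruent to $\deg b$ modulo $1$. If $\nu(\ee(\deg b))$ were zero, each such form would equal $df_\varepsilon\wedge\eta$ by (B2). It would then be congruent to $d\eta$, whose degree is smaller by one. By induction all these forms would lie in the image, a contradiction.
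\end{proof}

For a cyclic group $A$, we write $A^2$ for the subgroup of squares.

\begin{lemma}\label{ext}
Let $\zeta$ be a character of a finite cyclic group $G$ of diagonal matrices. Let $A_1,\dots,A_r$ be nontrivial finite cyclic diagonal groups which move disjoint sets of variables. Suppose that every extension of $\zeta$ to $GA_1\cdots A_r$ is trivial on some $A_i$. Then one of the following holds:
\begin{itemize}
\item[(i)] some $A_i$ is contained in $\ker\zeta$;
\item[(ii)] $G$ contains an element $g=\prod_{i\in S}g_i\ne1$ of $2$-power order, with $1\ne g_i\in A_i$ and $A_i^2\subset\ker\zeta$ for $i\in S$, such that $\zeta(g)=(-1)^{|S|+1}$.
\end{itemize}
\end{lemma}

\begin{proof}
Assume that (i) fails. Choose a Sylow subgroup $C_i\not\subset\ker\zeta$ of each $A_i$, with $C_i^2\not\subset\ker\zeta$ if possible. There are no nontrivial characters $\psi_i$ of the $C_i$ whose product agrees with $\zeta$ on $G\cap\prod C_i$. This condition splits over the primes, so it fails for some prime $p$. Keep only the $C_i$ which are $p$-groups.

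Let $g=\prod g_i$ generate $G\cap\prod C_i$, with $g_1$ of maximal order. For any nontrivial $\psi_2,\psi_3,\dots$, the equation $\prod\psi_i(g_i)=\zeta(g)$ can be solved for $\psi_1$, and its only solution must be the trivial one. Hence $g_1$ generates $C_1$, and $\prod_{i\ge2}\psi_i(g_i)=\zeta(g)$ for every choice.

It follows that $g_i=1$ or $|C_i|=2$ for each $i\ge2$, and that $\zeta(g)=(-1)^{|S|+1}$ for $S=\{i:g_i\ne1\}$. Since $g^2$ generates $C_1^2$, we have $C_i^2\subset\ker\zeta$ for all $i\in S$. Thus $p=2$, and $A_i^2\subset\ker\zeta$ by the choice of $C_i$.
\end{proof}

Suppose now that all weights are less than $1/2$. By (B3), each variable $x$ has a monomial $x^ax'$ of degree one, with $a\ge2$ and possibly $x'=x$. We call $x'$ a \emph{possible parent} of $x$. An element of $G$ which fixes $x$ also fixes $x'$.

A \emph{graph} is a choice of one such monomial for each $x$. We call it the \emph{own monomial} of $x$, and call $x$ a \emph{child} of its \emph{parent} $x'$. A \emph{terminal set} is a minimal nonempty set closed under passing to children. Terminal sets are disjoint, and each has a \emph{terminal group} preserving all the chosen monomials:
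\begin{itemize}
\item a childless variable with own monomial $x^ax'$ has the group of $a$th roots of unity acting on $x$;
\item a cycle $U$ with no further children, possibly a loop, has the group generated by $t_U$.
\end{itemize}

We need one modification. Let $w,y,Z,Z^*$ be distinct variables. Suppose that $w$ and $Z$ have own monomials $w^by$ and $Z^2y$, that $b$ is odd, that $Z$ is childless, and that $Zw^cZ^*$ has degree one for some $c\ge1$. Replace the own monomial of $y$ by $Zw^cZ^*$. Regard $\Delta=\{w,Z,y\}$ as a single vertex, with this own monomial and with parent $Z^*$. The result is a \emph{modified graph}. Its terminal sets and groups are defined as before, except that a childless $\Delta$ has the group
\[
(w,Z,y)\mapsto(\omega^2w,\ \omega^bZ,\ \omega^{-2b}y),\qquad\omega^{b+2c}=1.
\]

\begin{lemma}\label{graph}
Suppose that $\zeta^d=1$ and $\nu(\zeta)=0$. Then the terminal groups of any graph or modified graph satisfy (i) or (ii) of Lemma~\ref{ext}. The same holds for a graph on the variables other than $y$ and $Z$, provided that $Z^2y$ has degree one and $G$ acts faithfully on these other variables.
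\end{lemma}

\begin{proof}
Let $\ell\ne0$ be a linear form on exponents which kills all the chosen monomials, except possibly the own monomial of one vertex $o$. At any other vertex, $\ell$ vanishes if and only if it vanishes at the parent. Passing to the parent at least doubles $|\ell|$, except at $\Delta$. There the values are $(2,b,-2b)s$, and two steps later the absolute value is at least $2(b+2c)|s|$, which exceeds all three.

A chain of parents starting in the support of $\ell$ must therefore reach $o$. So the exponents are independent, and the form $\beta_j$ dual to an own monomial is nonzero on its vertex and all descendants. In particular $\beta_j$ is nonzero on every variable of some terminal set.

Suppose that (i) and (ii) fail. By Lemma~\ref{ext}, some Laurent monomial restricts to $\zeta$ on $G$ and is nontrivial on every terminal group. Apply Lemma~\ref{nonvan} to its exponent. Every terminal set contains a covered variable, since otherwise its group would act trivially on that monomial. For a generic $\lambda$ supported on the covered variables, we thus have $\beta_j(\lambda)\ne0$ for every own monomial.

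This verifies the hypothesis of Lemma~\ref{nonvan}, except for the variable $y$ in a modified graph. Let $\beta$ and $\beta'$ be dual to $Z^2y$ and $Zw^cZ^*$, so that $2\beta+\beta'$ is the $Z$-coordinate. If $y$ is uncovered, then $\beta$, and hence $\beta'$, is integral on our exponent. So $Z$ is uncovered, and $2\beta(\lambda)=-\beta'(\lambda)\ne0$. In every case we obtain $\nu(\zeta)>0$, a contradiction.
\end{proof}

\subsection{Reduced characters}

Call a character $\zeta$ of $G$ \emph{reduced} if all weights are less than $1/2$, and $\ker\zeta$ contains neither a reflection nor an element $t_U^2$ with $U\ne\varnothing$.

\begin{proposition}\label{reduced}
Let $\zeta$ be reduced, with $\nu(\zeta)=0$. Then $d$ is even. Let $\iota$ be the involution in $G$, and let $Z_1,\dots,Z_k$ be the variables which it moves. Then:
\begin{itemize}
\item[(a)] $k\ge2$ and $\zeta(\iota)=(-1)^{k+1}$, and there are distinct variables $y_i$ such that $Z_i^2y_i$ has degree one;
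\item[(b)] every monomial of degree one is even in each $Z_i$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1: proof of (a).} Apply Lemma~\ref{graph} to any graph. As $\zeta$ is reduced, (ii) holds, and the terminal groups indexed by $S$ have order two and belong to childless variables. So $g=\iota$, each $Z_i$ has own monomial $Z_i^2y_i$, and $\zeta(\iota)=(-1)^{k+1}$. If $k=1$, then $\iota$ is a reflection in $\ker\zeta$. Hence $k\ge2$.

Each $Z_i$ has weight greater than $1/4$. A monomial of degree one is $\iota$-invariant, so it has either no factor $Z_i$ or exactly two, counted with multiplicity. Consequently no $Z_i$ is a possible parent. Applying (B3) to the $Z_i$ of a given weight, we can choose the $y_i$ distinct. All graphs below use the monomials $Z_i^2y_i$. Note that an element of $G$ which fixes some $Z_j$ has odd order.

\emph{Step 2: symmetries with small support.} We claim that for each $i$ there is a subgroup $\Gamma_i\le G$, of odd order $N_i$, which moves precisely $y_i$, $Z_i$ and a set $B_i$ containing no $y_j$ or $Z_j$, and which is of one of four types.
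\begin{itemize}
\item[(I)] $B_i=\varnothing$.
\item[(II)] $B_i=\{w\}$, and $w^{N_i}x$ has degree one for a variable $x$ fixed by $\Gamma_i$.
\item[(III)] $B_i$ is a cycle, on which a generator of $\Gamma_i$ acts as $t$.
\item[(IV)] $B_i=\{w\}$, and $y_i$ is the only possible parent of $w$. There are monomials $w^by_i$ and $Z_iw^cZ_j$ of degree one, with $j\ne i$, $c\ge1$ and $N_i=b+2c$.
\end{itemize}
In types (II)--(IV), moreover, $\Gamma_i$ lies in $\ker\zeta$ and acts faithfully on each variable of $B_i$.

Suppose first that some $w\ne y_i,Z_i$ has $y_i$ as its only possible parent, with monomial $w^by_i$. Then $w$ is not a $Z_j$. Since $2q_{Z_i}=bq_w$ and $\iota$ fixes $w$, the exponent $b$ is odd. By (B3) there is a monomial $xw^cZ_i^l$ of degree one with $x\ne y_i$. If its degree in $Z_i$ were even, replacing $Z_i^2$ by $w^b$ would give $w$ another possible parent. So it is $Z_iw^cZ_j$ with $j\ne i$, and $c\ge1$.

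Apply Lemma~\ref{graph} to the modified graph. In case (ii), $g$ moves $Z_j$, because $\iota$ is a power of $g$. Since $Z_j$ now has a child, it would lie in a terminal cycle $U$ with $t_U^2\in\ker\zeta$, which is excluded. So (i) holds, necessarily for the group of $\Delta$. This is type (IV).

Otherwise there is a graph on the variables other than $y_i,Z_i$. If $G$ does not act faithfully on them, the kernel is of type (I). If it does, apply Lemma~\ref{graph}. The $Z_j$ with $j\ne i$ are terminal, with groups of order two. In case (ii), $g^2$ fixes them, so $g=\iota$ and $|S|=k-1$, contradicting (a). For the same reason the group in (i) is not that of a $Z_j$. It therefore lifts to a subgroup of $\ker\zeta$ of odd order. This subgroup moves $y_i$ and $Z_i$, because $\zeta$ is reduced. It is of type (II) or (III).

\emph{Step 3: the $B_i$ are disjoint, and type (IV) does not occur.} For $i\ne j$ we have $\Gamma_j\not\subset\Gamma_i$, and hence $N_j\nmid N_i$, as $G$ is cyclic. Let $w\in B_i\cap B_j$. If $i$ had type (III), then $N_i=u_w$ would be a multiple of $N_j$. So $i$ and $j$ both have type (II) or (IV).

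The group $\Gamma_i$ acts faithfully on $y_i$, since it contains no reflection. Also $w$ is not a possible parent of $y_i$, since $\Gamma_j$ fixes $y_i$ and moves $w$. So the exponent of $y_i$ in an own monomial of $y_i$ is divisible by $N_i$. Together with the symmetric statement, this gives
\begin{equation}\label{small}
0<N_iq_{y_i}\le1,\qquad0<N_jq_{y_j}\le1.
\end{equation}

Suppose that both have type (II). As $N_j\nmid N_i$, the group $\Gamma_j$ moves the variable $x$ in $w^{N_i}x$, so $x=y_j$. Thus $q_{y_j}=1-N_iq_w$, and likewise $q_{y_i}=1-N_jq_w$. Then $N_iq_{y_i}-N_jq_{y_j}=N_i-N_j$ is a nonzero integer, contradicting \eqref{small}.

It remains to exclude type (IV). Let $i$ have this type, and take the index $j$ from its definition. Since $\Gamma_j$ preserves $Z_iw^cZ_j$, we have $w\in B_j$. The only possible parent of $w$ is $y_i$, so $j$ has type (II) and $N_j=b$. From $q_{y_i}=1-bq_w$ and $q_{y_i}+q_{y_j}=2cq_w$ we get
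\[
N_iq_{y_i}+N_jq_{y_j}=2c\ge2.
\]
By \eqref{small}, $q_{y_j}=1/b$. Then $q_{Z_j}=(b-1)/(2b)$ has odd denominator, although $\iota$ moves $Z_j$. This is a contradiction.

\emph{Step 4: proof of (b).} Take a counterexample with $n$ minimal, and a monomial of degree one containing $Z_iZ_j$ with $i\ne j$. Its factors in the variables moved by $\Gamma_i$ and by $\Gamma_j$ are disjoint. One of them, say the first, has degree at most $1/2$. Drop the index $i$ and write this factor as $Z\mu$.

The monomial $Z\mu$ is $\Gamma$-invariant, and $2\deg\mu\le q_y$. So $\mu$ is a nonconstant monomial in $B$, and $\Gamma$ acts on $y$ as on $\mu^2$. In an own monomial $y^ay^*$ of $y$, replace $y$ by $\mu^2$ and delete any variable fixed by $\Gamma$. We obtain a nonconstant invariant monomial $\mu'$ in $B$ with $\deg\mu'\le1$. Equality requires $2\deg\mu=q_y$.

In type (III), invariance makes $\deg\mu'$ an integer, so equality holds. The generator of $\Gamma$ then acts as $t$ on $B$, on $y$ and on $Z^2$. Its square is $t_U^2$ for $U=B\cup\{y,Z\}$, which is excluded.

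In type (II), $\mu=w^r$ for some $r\ge1$. Since $\deg w^N>1/2$, we have $\mu'=w^N$. As $N$ is odd, it follows that $y^*=w$ and $N=2ar+1$. We shall construct a smaller counterexample. Put
\[
W=w^N,\qquad y'=yw^{-2r},\qquad Z'=Zw^r.
\]
With $x$ as in (II), their weights are $1-q_x$, $q_x/a$ and $(1-q_x/a)/2$. The group $G$ acts on them as on $w^N$, $y^N$ and $Z^N$.

The new weights are admissible. To see this, take $f$ generic. In any of its monomials, $y^\alpha w^\beta Z^\gamma=y'^\alpha Z'^\gamma w^{2r\alpha+\beta-r\gamma}$ with $\gamma\le2$. The last exponent is a multiple of $N$ greater than $-N$. So $f$ is a polynomial in the new variables, of the form
\[
f^\Gamma+Z'f_1+Z'^2(c_1y'+f_2)+W(c_2y'^a+\cdots),\qquad c_1c_2\ne0.
\]
Here $f^\Gamma$ is the restriction of $f$ to the $\Gamma$-fixed variables, and $f_1,f_2$ involve only those variables. Where $W\ne0$ the substitution is a local isomorphism, so there is no critical point. At a critical point with $W=0$, the derivative in $y'$ gives $Z'=0$. Then (B1) shows that the fixed variables vanish, and the derivative in $W$ gives $y'=0$.

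The multiplicity of $\zeta$ is unchanged. Indeed, let $Z(g)$ be the scalar by which $g\in G$ acts on $Z$. The factor of $w,y,Z$ in (B1) is
\[
\frac{[g\text{ fixes }w]+aZ(g)[g\text{ fixes }y]}{q_w}-1.
\]
The factor of $W,y',Z'$ is given by the same expression in the new variables, and this is the average of the old factor over $g\Gamma$.

Now delete $W$ and $x$ by (B4). All remaining weights are less than $1/2$. An element of $G$ which fixes $Z'$ can be multiplied by an element of $\Gamma$ so as to fix $Z$, and then it fixes $y,w,x$. Hence the group of the new system is $G/\Gamma$, and its involution moves $Z'$ and the other $Z_l$.

A reflection in $G/\Gamma$ must fix $Z'$. Otherwise it would fix $y'$, so it would be the involution, which moves $k\ge2$ variables. Every reflection thus lifts to a reflection in $G$. If $g\in G$ acts on the new system as some $t_U^2$, then $g$ or $gt^{-2}$ fixes $Z'$, so $g\Gamma$ contains an element $t_{U'}^2$ of the old system. Since $\Gamma\subset\ker\zeta$, the character $\zeta$ is still reduced.

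Finally, in our original monomial replace $Z\mu$ by $Z'$ and $x$ by $y'^a$. The result has degree one and is odd in $Z'$. This contradicts the minimality of $n$.
\end{proof}

\subsection{Balanced weights}

\begin{proof}[Proof of Theorem~\ref{balance}]
We use induction on $n$, and for fixed $n$ on $d$. Since $e$ is not balanced, it divides some $u_x$. We may therefore assume that $\zeta^d=1$, as otherwise all $\nu(\zeta\psi)$ vanish. The deletions in (B4) do not affect whether $e$ is balanced, so we may assume that all weights are less than $1/2$.

We regard $\nu$ as the Fourier transform of the trace function on $G$. The transform of a function supported on the stabilizer of $x$ is invariant under multiplication by $\xi_x$.

\emph{Case 1: $\ker\zeta$ contains $t_U^2=t^k$ with $U\ne\varnothing$.} Suppose that $e\mid u_x$ for some $x\in U$. Then $k\equiv2\pmod e$, so $\gcd(e,\ord\zeta)\le2$. The numbers $\zeta\psi$ are then Galois conjugate, and we are done.

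Otherwise $\psi^k=1$. The set $U$ and its complement are the fixed variables of $t^{k-2}$ and $t^k$, so both are admissible. By (B1), $\nu$ is the convolution of their multiplicity functions $\nu_1$ and $\nu_2$. Eigenvalues of the first system satisfy $\xi^k=\xi^2$, and those of the second satisfy $\xi^k=1$. Hence
\[
\nu(\xi)=\nu_1(1)\nu_2(\xi)+\nu_1(-1)\nu_2(-\xi)\qquad\text{when }\xi^k=1.
\]
Both terms vanish at $\zeta$, and induction applies to each.

\emph{Case 2: $\ker\zeta$ contains a reflection $g$ of order $N$, moving $w$.} Then $f$ is a polynomial in $w^N$ and the other variables. We may assume that $Nq_w<1$, since equality falls under Case 1. Taking $w^N$ as a variable gives an admissible system with group of order $d/N$, with the same numerators, and with $u_w$ replaced by $u_w/N$. By (B1), its multiplicities agree with $\nu$ on characters trivial on $g$.

If $\psi(g)=1$, then $e\mid u_w$ is equivalent to $e\mid u_w/N$, and induction applies. If $\psi(g)\ne1$, then $e$ can divide only $u_w$, so $\psi$ is a power of $\xi_w$. By (B1), the trace is the sum of a function supported on the stabilizer of $w$ and a function invariant under translation by $g$. The first contributes a constant to $\nu(\zeta\psi)$, and the second contributes zero.

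\emph{Case 3: $\zeta$ is reduced.} By Proposition~\ref{reduced}, $f$ is a polynomial in the $Z_i^2$ and the other variables. For $T\subset\{1,\dots,k\}$, take $Z_i^2$ as a variable for $i\in T$ and delete it together with $y_i$. By (B4) this gives an admissible system. Its trace function is
\[
\tr_T=\phi\prod_{i\notin T}(1+o_i),\qquad o_i(g)=Z_i(g)[g\text{ fixes }y_i]/q_{y_i},
\]
where $\phi$ comes from the variables other than the $y_i$ and $Z_i$. By (B1), this is the trace on the part of $H$ invariant under the sign changes of the $Z_i$ with $i\in T$. Hence its transform satisfies $\nu_T(\zeta)=0$. Translation by $\iota$ preserves $\phi$ and changes the sign of each $o_i$. Also $u_{Z_i}=2u_{y_i}$ and $v_{Z_i}=u_{y_i}-v_{y_i}$.

Suppose that $\psi(\iota)=1$. Then $e$ divides both or neither of $u_{y_i},u_{Z_i}$, so it is unbalanced in each of the smaller systems. The function $\sum_T(-1)^{|T|}\tr_T=\phi\prod o_i$ involves only characters with value $(-1)^k$ at $\iota$. Thus $\nu(\zeta\psi)$ is an alternating sum of the $\nu_T(\zeta\psi)$ with $T\ne\varnothing$, and induction applies.

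Suppose that $\psi(\iota)=-1$. Then the variables with $e\mid u_x$ are among the $Z_i$. Let $Z_1$ be one of them. The ratio of two roots of order $e$ is a power of $\xi_{y_1}$, so any multiple of $o_1$ contributes a constant to $\nu(\zeta\psi)$.

If there are at least two such variables, we can choose $Z_1$ so that $e$ stays unbalanced after its deletion. Otherwise each deletion would restore the balance, forcing all their numerators to be congruent modulo $e$; but a nonempty family of congruent numerators is unbalanced. Now $\tr-\tr_{\{1\}}$ is a multiple of $o_1$, and induction applies to $\nu_{\{1\}}$.

If $Z_1$ is the only one, use
\[
\sum_{T\not\ni1}(-1)^{|T|}\tr_T=\phi\prod_{i\ge2}o_i+\phi\prod_{i\ge1}o_i.
\]
Since $\zeta\psi(\iota)=(-1)^k$, the first term on the right contributes zero at $\zeta\psi$, and the second contributes a constant. Induction applies to the terms on the left with $T\ne\varnothing$.
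\end{proof}

\section{The integral monodromy}

\subsection{A cyclotomic model for the torsion}

Let $p_1<p_2<\cdots$ be the primes dividing $d$. For $j\ge0$ choose a positive integer $\eta_j$ which is $1$ modulo the primary parts of $d$ at $p_1,\dots,p_j$, and $0$ modulo the others. Let $p_j'=p_j$ if $p_j$ is odd, and $p_j'=4$ otherwise. Put $\epsilon_j(x)=1$ if the least positive residue of $v_x^*$ modulo $p_j'$ is less than $p_j'/2$, and $\epsilon_j(x)=0$ otherwise.

For a fixed set $Y$, let $n_Y(e)$ count its variables with $e\mid u_x$. Define $c_Y=c_Y'c_Y''$ by
\[
c_Y'(\zeta)=\prod_{\psi^d=1}\br\psi^{\lceil n_Y(\ord\psi)/2\rceil E_Y(\zeta/\psi)},
\qquad
c_Y''(\zeta)=\prod_x\prod_{j\ge1}\Bigl(\frac{R_{x,j}}{R_{x,j-1}}\Bigr)^{\epsilon_j(x)}.
\]
Here $x$ runs over the variables of $Y$, and
\[
R_{x,j}=\Theta_{u_x,v_x^*\eta_j}(E_Y;\zeta)\big/\Theta_{u_x,\eta_j}(E_Y;\zeta).
\]
Put $\rho_Y=\tau_Y/c_Y$.

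\begin{lemma}\label{abs}
If $\nu_Y(\zeta)=0$, then $|\rho_Y(\zeta)|^2\in\Q$.
\end{lemma}

\begin{proof}
We compare $|c_Y|^2$ with the product in Proposition~\ref{dual}, treating the $\psi$ of each order $e$ separately. If $E_Y(\zeta/\psi)$ is constant on them, they contribute $1$ to $c_Y''$ and rational numbers to the other two products.

Otherwise $e\ge3$, and $e$ is balanced for $Y$ by Theorem~\ref{balance}. Let $\{x,x'\}$ be one of the pairs. The number $r_j=|\br{\psi^{v_x^*\eta_j}}/\br{\psi^{\eta_j}}|$ is the same for $x$ and $x'$. If $p_j'\nmid e$, then $r_j=r_{j-1}$. If $p_j'\mid e$, then $\epsilon_j(x)+\epsilon_j(x')=1$. The product over $j$ thus telescopes to $|\br{\psi^{v_x^*}}/\br\psi|$. Including $c_Y'$, the pair contributes $|\br{\psi^{v_x^*}}|^{2E_Y(\zeta/\psi)}$ to $|c_Y|^2$, as required.
\end{proof}

Fix $p$ and $m_0$. Call a function of $s$, defined on a subset of $\{0,\dots,h\}$, \emph{coherent} if there is a unit $U\in A_h$ such that its value at each $s$ is $\sim U(\omega_s)$. Units of $A_l$ lift to $A_h$, because these rings are semilocal.

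\begin{lemma}\label{theta}
On the range $s\le\ord_pu$, the following functions are coherent:
\[
\Theta_{u,1}(E;m_s)/D(s)\qquad\text{and}\qquad
\Theta_{u,v\eta_j}(F;m_s)/\Theta_{u,\eta_j}(F;m_s),
\]
where $v\ge1$ is prime to $d$. Moreover, $\Theta_{u,v\eta_j}(F;m_0)\in\Q_p^*O^*$.
\end{lemma}

\begin{proof}
Let $a=v\eta_j$; this includes the case $a\equiv1\pmod d$. Substituting $\omega_s\psi$ for $\psi$ gives
\[
\Theta_{u,a}(F;m_s)=\prod_{\psi^u=1}\br{(\omega_s\psi)^a}^{F(\zeta_0/\psi)}.
\]
If the order of $\psi^a$ is not a power of $p$, then $1-\psi^az^a$ is a unit after adjoining $\psi$ to $A_h$. The product of these factors is Galois invariant over $\Q(\zeta_0)$, so it is a unit of $A_h$.

If $p^h\mid a$, the other factors equal $1$. Otherwise $p\nmid a$. Sum their exponents over the prime-to-$p$ part of $\psi$. The result depends only on the order of the $p$-part $\psi_p$, so it has the form $\sum_ib_i'[\psi_p^{p^i}=1]$, with $b_i'$ independent of $v$ and $s$. The product of these factors is therefore $\sim\prod_i\br{\omega_s^{ap^i}}^{b_i'}$.

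This product is $1$ for $s=0$. For $a=1$ and $F=E$ it is $D(s)$, since $b_i'=b_i$ for $i<\ord_pu$. Finally, $\br{\omega_s^{vk}}/\br{\omega_s^k}$ is, up to a rational factor, the value of the unit $1+z^k+\dots+z^{(v-1)k}$.
\end{proof}

\begin{proposition}\label{coh}
Suppose that $\nu(m_s)$ is constant for $s$ in a set $S$ with largest element $r$. Put $Y=X_{r-1}$, and interpret $\rho_Y$ as $1$ if $r=0$. With the homology bases of Proposition~\ref{local}, the function $\rho_X(m_s)/\rho_Y(m_s)$ is coherent on $S$.
\end{proposition}

\begin{proof}
For $r=0$ this follows at once from Proposition~\ref{local} and Lemma~\ref{theta}. Let $r\ge1$. By \eqref{diff}, $\nu_Y(m_s)=0$ on $S$. Since $n-n_{r-1}=n_X(p^r)$, parts (b) and (c) of Proposition~\ref{local} show that $\tau_X/\tau_Y$ is a coherent function times $D(s)^{\lceil n_X(p^r)/2\rceil}$. We prove the same for $c_X/c_Y$.

Define integers $w_u$ by $\sum_{e\mid u\mid d}w_u=\lceil n_X(e)/2\rceil$, so that $c_X'=\prod_u\Theta_{u,1}(E)^{w_u}$. We claim that on $S$
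\[
c_Y'\sim\prod_{p^r\nmid u}\Theta_{u,1}(E_Y)^{w_u}.
\]
Let $\psi$ have order $e$. If $p^r\mid e$, it contributes to neither side. Otherwise put $e'=\operatorname{lcm}(e,p^r)$. The coefficient of $E_Y(\zeta/\psi)$ in its exponent on the right is $\lceil n_X(e)/2\rceil-\lceil n_X(e')/2\rceil$. This equals $n_Y(e)/2$ when $n_Y(e)=n_X(e)-n_X(e')$ is even. When $n_Y(e)$ is odd, Theorem~\ref{balance} shows that the roots of order $e$ contribute rational numbers to both sides. This proves the claim.

Now consider the factors $\Theta_{u,a}$ of $c_X/c_Y$. Those with $p^r\nmid u$ combine into factors $\Theta_{u,a}(E-E_Y;m_s)$. By \eqref{nielsen}, $E-E_Y$ is invariant under multiplication by $p^r$th roots of unity. So these factors are independent of $s\in S$, and they are coherent by the last assertion of Lemma~\ref{theta}.

The factors with $p^r\mid u$ occur only in $c_X$. By Lemma~\ref{theta}, those in $c_X''$ are coherent. Those in $c_X'$ give a coherent function times $D(s)$ to the power $\sum_{p^r\mid u}w_u=\lceil n_X(p^r)/2\rceil$.
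\end{proof}

\subsection{Removing roots of unity}

\begin{proposition}\label{rational}
The representatives of the orbits of simplices can be chosen so that $\rho_Y(m)\in\Q^*$ for every fixed set $Y$ and every $m\mid d$ with $\nu_Y(m)=0$.
\end{proposition}

\begin{proof}
If $m\nmid d_Y$, then $\tau_Y(m)=c_Y(m)=1$. This also disposes of the empty fixed set. We treat the others in order of increasing dimension. Let $\mathcal Z$ be the set of $m\mid d_Y$ with $\nu_Y(m)=0$, and let $\zeta_m$ denote the image of $t$ in $\Q[t]/(\Phi_m)$.

Let $m\in\mathcal Z$. Apply Proposition~\ref{coh} to $Y$ at every prime, with $S$ a single element. It shows that $\rho_Y(m)$ is a rational multiple of a unit of $\Z[\zeta_m]$. By Lemma~\ref{abs}, all conjugates of this unit have absolute value one. By Kronecker's theorem, $\rho_Y(m)\sim\zeta_m^{j(m)}$ for an integer $j(m)$.

Suppose that $m,m'\in\mathcal Z$ and that $m'/m>1$ is a power of $p$. Apply Proposition~\ref{coh} to these two orders. The smaller fixed set has already been treated. So some $U\in\Z_p[t]$ takes values in $\Z_p^*\zeta_m^{j(m)}$ and $\Z_p^*\zeta_{m'}^{j(m')}$ at $\zeta_m$ and $\zeta_{m'}$. Since $\Phi_m$ divides $\Phi_{m'}$ modulo $p$, the root of unity $\xi=\zeta_m^{j(m)-j(m')}$ is congruent to a rational integer modulo $p$. This forces $\xi=\pm1$, since otherwise $1,\xi$ are part of an integral basis of $\Q(\xi)$. Thus
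\begin{equation}\label{cong}
2j(m)\equiv2j(m')\pmod m.
\end{equation}

For each $p$, let $s_p$ be the largest $r\le\ord_pd_Y$ for which the sign in \eqref{diff}, applied to $Y$, is positive. Put $s_p=0$ if there is none. Changing the exponent of $p$ in $m$ to $s_p$ does not increase $\nu_Y(m)$, so it preserves $\mathcal Z$.

Fix $p$, and make this change at all other primes, one at a time. By \eqref{cong}, the class of $2j(m)$ modulo the $p$-part of $m$ is unchanged. The resulting elements of $\mathcal Z$ differ only by powers of $p$. Let $j_p$ be the value of $j$ at the largest. Then \eqref{cong} gives $2j(m)\equiv2j_p$ modulo the $p$-part of $m$, for all $m\in\mathcal Z$. By the Chinese remainder theorem there is a single $j$ with $\rho_Y(m)\sim\zeta_m^j$ on $\mathcal Z$.

Translate the representative of one orbit of top-dimensional simplices of $Y$ by $t^{\pm j}$, with the sign chosen to cancel this factor. The orbit has length $d_Y$, so only fixed sets containing $Y$ are affected.
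\end{proof}

\subsection{From local to global}

\begin{proof}[Proof of Theorem~\ref{main}]
Choose orbit representatives as in Proposition~\ref{rational}. Identify $M\otimes\Q$ with $H\otimes\Q$. After rescaling one basis vector for each $m$ with $\nu(m)>0$, we may assume that the standard generators of $M$ give the torsion $c_X(m)$.

By Proposition~\ref{local}(a), for each $p$ there is an isomorphism $\phi_p\colon M\otimes\Z_p\to H\otimes\Z_p$ taking the standard generators to the generators chosen there. The $\phi_p$ form an element $\phi$ of $\prod_m\mathrm{GL}_{\nu(m)}(\mathbb A_m)$, where $\mathbb A_m$ is the ring of finite ad\`eles of $\Q(\zeta_m)$. The determinant of $\phi_p$ at $m$ is $\pm\rho_X(m)^{\pm1}$, computed in the $p$-adic bases, with exponent depending only on $n$. Propositions~\ref{coh} and~\ref{rational} therefore give
\begin{equation}\label{det}
\det\phi_p(m)=r_p(m)\,U_{p,\nu(m)}(\zeta_m),\qquad r_p(m)\in\Q_p^*,\quad U_{p,k}\in\Z_p[G]^*.
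\end{equation}

Let $\mathcal K$ be the group of id\`eles generated by $\prod_m\Q(\zeta_m)^*$ and the determinants of $\prod_p\Aut(M\otimes\Z_p)$. We claim that $\det\phi\in\mathcal K$.

Multiply the $k$th summand of $M\otimes\Z_p$ by a unit $U$ and the next by $U^{-1}$. The determinant is $U(\zeta_m)$ if $\nu(m)=k$, and $1$ otherwise. So the second factor of \eqref{det} lies in $\mathcal K$, and so does $\prod_p\Z_p[G]^*$. After multiplying by a rational number for each $m$, we may assume that all $r_p(m)$ lie in $\Z_p^*$. Put $r_p(m)=1$ when $\nu(m)=0$. For $p\nmid d$, the function $r_p$ is then a unit of $\Z_p[G]$.

Let $p\mid d$. By M\"obius inversion, $r_p$ is a product of functions $r^{[m\mid k]}$ with $k\mid d$ and $r\in\Z_p^*$. For one of these, choose a positive integer $a$ congruent to $r$ modulo $p^h$ and to $1$ modulo $d/p^h$. Consider the global units
\[
\br{\zeta_m^{ak}}/\br{\zeta_m^k}=(1+\zeta_m^k+\dots+\zeta_m^{(a-1)k})\,a^{-[m\mid k]}.
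\]
For primes $\ell\nmid d$, the left side is a unit of $\Z_\ell[G]$. For $\ell\mid d$, the sum on the right is one. So $\mathcal K$ contains the id\`ele equal to $a^{[m\mid k]}$ at the primes dividing $d$, and to $1$ elsewhere. For $\ell\mid d$, a $\Z_\ell$-valued function of $m$ which is $1$ modulo $d$ is a unit of $\Z_\ell[G]$. Hence $\mathcal K$ contains the id\`ele equal to $r^{[m\mid k]}$ at $p$ and to $1$ elsewhere. This proves the claim.

After changing the rational identification and composing the $\phi_p$ with automorphisms of $M\otimes\Z_p$, we thus have $\det\phi=1$. By strong approximation, $\prod_m\mathrm{SL}_{\nu(m)}(\Q(\zeta_m))$ is dense in $\prod_m\mathrm{SL}_{\nu(m)}(\mathbb A_m)$. Since $\prod_p\Aut(M\otimes\Z_p)$ is open, there is an automorphism $\phi_0$ of the $\Q[G]$-module $M\otimes\Q$ with $\phi_0(M\otimes\Z_p)=H\otimes\Z_p$ for all $p$. Hence $\phi_0(M)=H$.
\end{proof}

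\begin{example}
The weights $(2,3,4)/14$ are admissible. They belong to no invertible polynomial, because the first variable is the only possible parent of each of the others. The characteristic polynomial is $(z^{14}-1)^5(z^7-1)^{-2}(z-1)^{-1}$, so
\[
H\cong\bigl(\Z[z]/(z^{14}-1)\bigr)^2\oplus\Z[z]/(\Phi_2\Phi_7\Phi_{14})\oplus\bigl(\Z[z]/(z^7+1)\bigr)^2.
\]
\end{example}

\section{Eigenvalues of maximal order}

Proposition~\ref{reduced} also proves the conjecture of K.~Saito recorded as Problem~5 in \cite{HZ}, under the usual normalization of the weights.

\begin{corollary}
If all weights are at most $1/2$, then the monodromy has an eigenvalue of order $d$ or $d/2$.
\end{corollary}

\begin{proof}
Delete the variables of weight $1/2$. This changes the eigenvalues by a common sign. Let $\zeta$ be a faithful character of the group of the remaining system. If $\zeta$ is an eigenvalue there, the corresponding eigenvalue $\pm\zeta$ of $f$ has order $d$ or $d/2$.

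Otherwise Proposition~\ref{reduced} applies. The group then has even order, which equals $d$, and $k$ is even. Put $\xi=\zeta^2$, except that we take $\xi=\zeta^4$ if $d\equiv4\pmod8$ and the common sign is negative.

Every nontrivial element of $\ker\xi$ moves all the $Z_i$, so it is not a reflection. Nor is it of the form $t_U^2$, since that would give $4q_{Z_1}\in\Z$, whereas $1/4<q_{Z_1}<1/2$. Thus $\xi$ is reduced. As $\xi(\iota)=1\ne(-1)^{k+1}$, it is an eigenvalue of the remaining system. The corresponding eigenvalue of $f$ has order $d$ or $d/2$.
\end{proof}

\end{document}
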